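\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\Kt}{\widetilde K}

\begin{document}

\title{Sharp Decay Estimates for the Attractive Vlasov-Yukawa System below the Ground State}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the sharp energy threshold for dispersion in the attractive Vlasov-Yukawa (V-Y) system in dimensions 3 and 4. It is given by a steady state $f_*$. Among the solutions with less energy than $f_*$, those with less kinetic energy are global, scatter, and satisfy all the pointwise decay estimates that Duan proved for small data. The others never disperse, and in dimension 4 they blow up in finite time. No symmetry is assumed, and the mass, the support and the derivatives of the data can be arbitrarily large. At any energy, a global solution either decays at the sharp rates or retains a universal amount of potential energy on average. In dimension 2, we show that the threshold for $L^2$ decay of the density is $\|f_0\|_{L^\infty}=1/(2\pi)$.
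\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the attractive Vlasov-Yukawa (V-Y) system
\begin{gather}
\partial_t f+v\cdot\nabla_x f+\nabla_x\phi\cdot\nabla_v f=0,\quad x,v\in\R^n,\label{eq.vlasov}\\
\phi-\triangle\phi=\rho(f),\qquad \rho(f)(t,x)=\int_{\R^n}f(t,x,v)\dd v,\label{eq.yukawa}\\
f(t=0)=f_0.
\end{gather}
The datum $f_0$ is always non-negative, not identically zero, and of class $C^N_c$ for some $N\geq1$. We denote by $[0,T^+)$ the maximal interval of existence. We have $\phi=G*\rho(f)$, where the Green's function $G\in L^1(\R^n)$ satisfies
\begin{equation}\label{eq.green}
|\nabla G(x)|\lesssim |x|^{1-n}e^{-|x|/2},\qquad |\nabla^2G(x)|\lesssim|x|^{-n}e^{-|x|/2}.
\end{equation}
The flow conserves the $L^p$ norms of $f$ and the energy
$$\E[f]=K[f]-W[f],\qquad K[f]=\frac12\iint|v|^2f\dd x\dd v,\qquad W[f]=\frac12\int\rho(f)\phi\dd x=\frac12\|\phi\|_{H^1}^2.$$
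If $f$ is a solution, so is $\lambda^{n-2}f(t/\lambda,x,\lambda v)$. For $n\geq3$ we can therefore normalize the data by $f_0\leq1$.

Duan \cite{Duan} proved that the density and its derivatives decay at the rates of free transport, provided that at least $2n$ weighted derivatives of $f_0$ are small in $L^1$. Some restriction on the data is necessary, because the attractive system has steady states. Our aim is to identify the right one. We show that it involves neither derivatives nor the mass, and we determine the optimal constant.

The proof has two parts. The first is variational. In the potential well below the ground state, the energy measured relative to the expanding flow $v=x/t$ is a Lyapunov function, and this yields a uniform bound on $\iint|x-tv|^2f$. The second part shows that this single integral bound, however large, implies a pointwise bound on $|x-tv|$ on the support of $f$, see Proposition \ref{pr.main}. For this we send $t=\infty$ to a finite time and apply Serre's compensated integrability to each dyadic piece $|x-tv|\sim2^j$ of the solution.

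\subsection{The Main Results}

\begin{definition}\label{def.disp}
We say that $f$ \emph{disperses} if $T^+=\infty$, the profile $f(t,x+tv,v)$ is bounded in $C^N$ and supported in a fixed compact set, and there are a constant $C$ and a function $f_\infty$ such that, for all $t\geq0$,
\begin{gather}
|\partial_x^\alpha\rho(f)|(t,x)\leq\frac{C}{(1+t+|x|)^{n+|\alpha|}},\qquad|\alpha|\leq N,\label{eq.sharp}\\
\|f(t,x+tv,v)-f_\infty(x,v)\|_{C^{N-1}}\leq\frac{C}{(1+t)^{n-1}}.\label{eq.scatter}
\end{gather}
\end{definition}

Let $\omega_n$ be the volume of the unit ball. For $n=3,4$, the equation
\begin{equation}\label{eq.Q}
Q-\triangle Q=\omega_n(2Q)^{n/2}
\end{equation}
has a unique positive radial solution in $H^1(\R^n)$, which decays exponentially \cite{Weinstein,Kwong}. The \emph{ground state}
$$f_*(x,v)=\mathbf 1_{\{|v|^2<2Q(x)\}}$$
is a stationary weak solution of \eqref{eq.vlasov}-\eqref{eq.yukawa} with potential $Q$. We write $K_*$, $W_*$ and $\E_*$ for its kinetic, potential and total energy. We will see that $\E_*=\frac{n-2}{2n}K_*>0$.

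\begin{theorem}[High Dimensional Case]\label{thm.high}
Let $n\in\{3,4\}$, $f_0\leq1$ and $\E[f_0]<\E_*$. Then $K[f_0]\neq K_*$, and the following holds.
\begin{enumerate}
\item If $K[f_0]<K_*$, then $f$ disperses.
\item If $K[f_0]>K_*$, then $\|\rho(f)(t)\|_{L^2}^2>2W_*$ on $[0,T^+)$. For $n=3$ the solution is global. For $n=4$ we have $T^+<\infty$, and the kinetic energy is unbounded.
\end{enumerate}
\end{theorem}

Above the ground state there is still a gap between dispersion and binding. In particular, if the potential energy tends to zero at all, then the sharp estimates hold.

\begin{theorem}[Arbitrary Energy]\label{thm.gap}
Let $n\in\{3,4\}$, $f_0\leq1$ and $T^+=\infty$, which is automatic if $n=3$. Then either $f$ disperses, or
$$\liminf_{T\to\infty}\frac1T\int_0^TW[f(t)]\dd t\geq\frac2n\,\E_*.$$
\end{theorem}

For $n=2$ equation \eqref{eq.Q} is linear, and the threshold becomes a condition on $\|f_0\|_{L^\infty}$ alone.

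\begin{theorem}[Low Dimensional Case]\label{thm.low}
Let $n=2$ and $A=\|f_0\|_{L^\infty}$. The solution is global. If $2\pi A<1$, there is $C>0$ such that
\begin{equation}\label{eq.low}
C^{-1}t^{-2(1-1/r)}\leq\|\rho(f)(t)\|_{L^r}\leq C\,t^{-2(1-1/r)},\qquad t\geq1,\quad1\leq r\leq2.
\end{equation}
If $2\pi A=1$, we still have $\|\rho(f)(t)\|_{L^2}\to0$. For every $A>1/(2\pi)$, there are data in $C_c^\infty$ with $\|f_0\|_{L^\infty}=A$ and $\inf_{t}\|\rho(f)(t)\|_{L^2}>0$.
\end{theorem}

\begin{remark}
The threshold in Theorem \ref{thm.high} is sharp, since $f_*$ does not disperse. Moreover, $f_*(x,v/\lambda)$ has $K=\lambda^{n+2}K_*$ and $W=\lambda^{2n}W_*$, so that $\E<\E_*$ for $\lambda\neq1$. After truncation and smoothing, both cases of the theorem therefore occur arbitrarily close to $f_*$.

The first case contains all data with $f_0\leq1$ and $K[f_0]<\E_*$, whose mass can be arbitrarily large. The vector fields of \cite{Duan} act on the profile as time-independent operators with polynomial coefficients. Hence the energies of order $N$ used there remain bounded for all these solutions.
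\end{remark}

\begin{remark}
There is no such threshold for $n\geq5$. Let $0\leq\chi\leq1$ be a bump function and $f_0=\chi(x/r)\chi(v/u)$, where $r^2u^{n-2}$ is a large fixed number. As $u\to\infty$, we have $K\sim r^nu^{n+2}\to0$ and $W/K\sim r^2u^{n-2}$, so $\E<0$. By \eqref{eq.P} and \eqref{eq.virial} below, these solutions blow up, as in \cite{Horst}.
\end{remark}

\begin{remark}
Theorem \ref{thm.low} is less complete than Theorem \ref{thm.high}. We do not prove pointwise decay or scattering for large data in the plane.
\end{remark}

\subsection{Previous Work}

For the Vlasov-Poisson system, decay of small solutions goes back to Bardos-Degond \cite{BD}. The sharp estimates for derivatives are due to Hwang-Rendall-Vel\'azquez \cite{HRV} and Smulevici \cite{Smulevici}. Small solutions of the V-Y system were studied by Choi-Ha-Lee \cite{CHL}, Duan \cite{Duan} and Iacobelli-Rossi-Widmayer \cite{IRW}. For large Vlasov-Poisson data in dimension 3, global existence was proved in \cite{Pfaffelmoser,LP}. In the repulsive case, Illner-Rein \cite{IR} and Perthame \cite{Perthame} obtained decay at non-sharp rates from the pseudo-conformal identity. We use their identity, as well as the pseudo-conformal change of variables, which was applied to scattering problems in \cite{FOPW}.

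The potential well argument is due to Payne-Sattinger \cite{PS}. Theorem \ref{thm.high} is a kinetic counterpart of the ground state dichotomies for the focusing Schr\"odinger equation \cite{KM,DHR}, although our proof needs no concentration-compactness. Variational thresholds for the gravitational Vlasov-Poisson system in dimension 4 were studied by Lemou-M\'ehats-Rapha\"el \cite{LMR}.

Compensated integrability was introduced by Serre \cite{Serre1}, who applied it to Vlasov equations in \cite{Serre2}. The works closest to Section \ref{sec.support} are those of Wang and Katriadakis. Wang used Serre's inequality to bound $\rho$ in $L^2_{t,x}$ \cite{Wang1}. He then used it with velocity weights to bound the velocities of the repulsive Vlasov-Poisson system in dimension 3 \cite{Wang2}. Katriadakis \cite{Katriadakis} applied it to subsets of the particles and obtained global existence for the repulsive system in dimension 4. Thus the idea of controlling fast particles in this way belongs to these authors. Here we use it at $t=\infty$, to obtain the exact rate of decay.

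\subsection{Outline of the Paper}

Section 2 collects the virial identities, a space-time estimate for velocity averages, and bounds on the force in pseudo-conformal variables. Theorems \ref{thm.high} and \ref{thm.gap} are proved in Section 3, and Theorem \ref{thm.low} in Section 4.

\section{Preliminaries}

\subsection{Notations and Local Theory}

The constant implicit in $\lesssim$ may depend on $n$, $N$ and the solution, but never on time or on a dyadic index. Given $t_0\geq1$, on which the constants may also depend, we write $\tau=t+t_0$.

Cutting $\nabla G$ smoothly at $|x|=\epsilon$ and using \eqref{eq.green}, we get
\begin{equation}\label{eq.log}
\|\nabla^2\phi\|_{L^\infty}\lesssim(1+|\log\epsilon|)\|\rho(f)\|_{L^\infty}+\epsilon\|\nabla\rho(f)\|_{L^\infty},\qquad0<\epsilon\leq1.
\end{equation}
The usual iteration along characteristics (see \cite{Rein}) uses only these bounds on the kernel. It gives a unique maximal solution with $f(t)\in C_c^N$, which can be continued as long as its support and its $C^1$ norm stay bounded.

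Finally, if $0\leq u\leq1$ is a function of $v\in\R^n$, comparison with the centered ball of volume $\int u$ gives
\begin{equation}\label{eq.bath}
\frac12\int|v|^2u\dd v\geq\kappa_n\Big(\int u\dd v\Big)^{1+2/n},\qquad\kappa_n=\frac{n}{2(n+2)}\,\omega_n^{-2/n}.
\end{equation}
Equality holds for indicator functions of centered balls.

\subsection{Virial Identities}

Set $\beta=\|\nabla\phi\|_{L^2}^2/\|\phi\|_{H^1}^2\in(0,1)$. By \eqref{eq.yukawa} and an integration by parts,
\begin{equation}\label{eq.P}
P:=-\int\rho(f)\,x\cdot\nabla\phi\dd x=\frac n2\|\phi\|_{L^2}^2+\frac{n-2}2\|\nabla\phi\|_{L^2}^2=(n-2\beta)W.
\end{equation}
We also define
$$I=\frac12\iint|x|^2f\dd x\dd v,\qquad\Kt=\frac12\iint\Big|v-\frac x\tau\Big|^2f\dd x\dd v,\qquad H=\Kt-W.$$
Note that $\Kt$ and $H$ are the kinetic and total energy of $f(t,x,v+x/\tau)$. This function has the same density and the same supremum as $f(t)$.

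\begin{lemma}
On $[0,T^+)$, we have
\begin{gather}
I''=2K-P,\label{eq.virial}\\
(\tau^2H)'=\tau(P-2W),\qquad\text{or equivalently}\qquad\tau H'=P-2\Kt.\label{eq.pc}
\end{gather}
\end{lemma}

\begin{proof}
We have $I'=\iint x\cdot v\,f$, and a second differentiation gives \eqref{eq.virial}. Since $\tau^2H=\tau^2\E-\tau I'+I$, we obtain $(\tau^2H)'=\tau(2\E-I'')=\tau(P-2W)$.
\end{proof}

\subsection{A Space-Time Inequality for Velocity Averages}

We use the following theorem of Serre \cite{Serre1,Serre2}, see also \cite[Theorem 3.1]{Serre3}. Let $S$ be a bounded, compactly supported field of symmetric positive semi-definite matrices of size $1+n$ on $\R^{1+n}$. If its row-wise divergence is a finite measure, with total mass $\|{\rm Div}\,S\|$, then
\begin{equation}\label{eq.serre}
\int_{\R^{1+n}}(\det S)^{1/n}\leq C_n\|{\rm Div}\,S\|^{1+1/n}.
\end{equation}

\begin{lemma}\label{lm.average}
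Let $u\in C_c^1([a,b]\times\R^n_q\times\R^n_p)$ satisfy $0\leq u\leq1$, vanish for $|p|>L$, and solve
$$\partial_su+p\cdot\nabla_qu+F(s,q)\cdot\nabla_pu=R,$$
with $F$ and $R$ continuous. Set $D=\|u(a)\|_{L^1_{q,p}}+\|R\|_{L^1_{s,q,p}}+L^{-1}\|Fu\|_{L^1_{s,q,p}}$. Then
$$\sup_{s\in[a,b]}\|u(s)\|_{L^1}\leq D,\qquad\int_a^b\!\!\int\rho(u)^{1+3/n}\dd q\dd s\leq C_nL\,D^{1+1/n}.$$
\end{lemma}

\begin{proof}
The first bound follows by integrating the equation. For the second, we use the variables $(s',q)$ with $s'=Ls$ and set
$$S=\int(1,p/L)\otimes(1,p/L)\,u\dd p,$$
extended by zero for $s\notin[a,b]$. For $a<s<b$,
$${\rm Div}\,S=\frac1L\int\big[(1,p/L)R+(0,F/L)u\big]\dd p.$$
The jumps at $s=a$ and $s=b$ have mass at most $2D$ each. Hence $\|{\rm Div}\,S\|\leq C_nD$.

Where $\rho(u)>0$, let $\bar p$ be the mean of $p$ and $\Pi=\int(p-\bar p)\otimes(p-\bar p)u\dd p$. Then $\det S=L^{-2n}\rho(u)\det\Pi$. A volume-preserving affine change of the variable $p$ makes $\bar p$ zero and $\Pi$ a multiple of the identity, so \eqref{eq.bath} gives $(\det\Pi)^{1/n}\geq\frac2n\kappa_n\rho(u)^{1+2/n}$. Therefore $(\det S)^{1/n}\geq\frac2n\kappa_nL^{-2}\rho(u)^{1+3/n}$. We conclude with \eqref{eq.serre} and ${\rm d}s'=L\dd s$.
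\end{proof}

\subsection{The Equation in Pseudo-Conformal Variables}

Define
$$s=-\frac1\tau\in[-1,0),\qquad q=\frac x\tau,\qquad p=\tau v-x,\qquad g(s,q,p)=f(t,x,v).$$
The map $(x,v)\mapsto(q,p)$ preserves volume. Along characteristics, ${\rm d}q/{\rm d}s=p$ and ${\rm d}p/{\rm d}s=\tau^3\nabla\phi(t,\tau q)$. Thus
\begin{equation}\label{eq.g}
\partial_sg+p\cdot\nabla_qg+F\cdot\nabla_pg=0,\qquad F=\Gamma_s*\rho(g),\qquad\Gamma_s(q)=|s|^{-3}(\nabla G)(q/|s|).
\end{equation}
For $n=3$ the kernel $\Gamma_s$ concentrates at the origin as $s\to0$, and no smoothing is left in the limit. The following bounds survive.

\begin{lemma}\label{lm.force}
Let $n\in\{3,4\}$, $s\in[-1,0)$ and $\varrho\geq0$ with $\|\varrho\|_{L^1}\lesssim1$. Then
\begin{equation}\label{eq.force1}
\int|\Gamma_s*\varrho|^{(n+k)/3}\dd q\lesssim\int\varrho^{1+k/n}\dd q,\qquad k=2,3.
\end{equation}
If moreover $\varrho\lesssim L^n$ with $L\geq1$, then
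\begin{equation}\label{eq.force2}
\|\Gamma_s*\varrho\|_{L^\infty}\lesssim|s|^{-3/4}L^3\|\varrho\|_{L^1}^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $n=3$. Then $\|\Gamma_s\|_{L^1}=\|\nabla G\|_{L^1}$, so Young's inequality gives \eqref{eq.force1} and $|\Gamma_s*\varrho|\lesssim L^3$. We also have $|\Gamma_s(q)|\lesssim|s|^{-1}|q|^{-2}$. Splitting the convolution at $|q|=r$, we find
$$|\Gamma_s*\varrho|\lesssim|s|^{-1}\inf_{r>0}\big(rL^3+r^{-2}\|\varrho\|_{L^1}\big)\lesssim|s|^{-1}L^2\|\varrho\|_{L^1}^{1/3}.$$
The geometric mean of these two pointwise bounds, with weights $\frac14$ and $\frac34$, implies \eqref{eq.force2}.

Let $n=4$. Then $|\Gamma_s(q)|\lesssim|q|^{-3}$, and the same splitting gives Hedberg's inequality \cite{Hedberg}
$$|\Gamma_s*\varrho|\lesssim\inf_{r>0}\big(r\mathcal M\varrho+r^{-3}\|\varrho\|_{L^1}\big)\lesssim\|\varrho\|_{L^1}^{1/4}(\mathcal M\varrho)^{3/4},$$
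where $\mathcal M$ is the Hardy-Littlewood maximal operator. Both claims follow, since $\mathcal M$ is bounded on $L^{1+k/4}$ and on $L^\infty$.
\end{proof}

\section{The Higher Dimensional Cases}

Throughout this section, $n\in\{3,4\}$ and $f_0\leq1$.

\subsection{Bootstrap Assumption}

Suppose that, for some $t_0\geq1$, the inequalities
\begin{equation}\label{eq.boot}
\Kt(t)<K_*,\qquad H(t)<\E_*
\end{equation}
hold at some time $t=t_1\in[0,T^+)$. We first show that they persist and that they force $\Kt\lesssim\tau^{-2}$. In Sections \ref{sec.support} and \ref{sec.der} we deduce that $f$ disperses.

\subsection{Improving the Bootstrap Assumption}

We introduce
$$\sigma=\frac{2n}{n+2}>1,\qquad\beta_*=\frac{n(n-2)}{2(n+2)},\qquad\eta(\beta)=\Big(\frac{1-\beta}{1-\beta_*}\Big)^{1-\beta_*}\Big(\frac\beta{\beta_*}\Big)^{\beta_*}\leq1.$$
Thus $\beta_*=\frac3{10}$ for $n=3$ and $\beta_*=\frac23$ for $n=4$. In both cases $n-2\beta_*=2\sigma$.

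\begin{lemma}\label{lm.GN}
We have $K_*=\sigma W_*$. For every non-zero compactly supported $f$ with $0\leq f\leq1$,
\begin{equation}\label{eq.adm}
W\leq W_*\,(K/K_*)^\sigma\,\eta(\beta).
\end{equation}
The same inequality holds with $\Kt$ in place of $K$.
\end{lemma}

\begin{proof}
The mean of $|v|^2/2$ over $\{|v|^2<2Q\}$ is $\frac n{n+2}Q$, so $K_*=\frac n{n+2}\int\rho(f_*)Q=\sigma W_*$. Since $\rho(f_*)$ is a multiple of $Q^{n/2}$, an integration by parts gives
$$P[f_*]=-\int\rho(f_*)\,x\cdot\nabla Q=\frac{2n}{n+2}\int\rho(f_*)Q=2\sigma W_*.$$
By \eqref{eq.P}, the value of $\beta$ at $f_*$ is $\beta_*$.

By \cite{Weinstein,Kwong}, the best constant in the Gagliardo-Nirenberg inequality
$$\|\psi\|_{L^{1+n/2}}\leq C_{GN}\|\psi\|_{L^2}^{1-\beta_*}\|\nabla\psi\|_{L^2}^{\beta_*}$$
is attained at $\psi=Q$. Together with H\"older's inequality and \eqref{eq.bath}, it gives
$$2W\leq\|\rho(f)\|_{L^{1+2/n}}\|\phi\|_{L^{1+n/2}}\leq C_{GN}\Big(\frac K{\kappa_n}\Big)^{\sigma/2}\Big(2W(1-\beta)^{1-\beta_*}\beta^{\beta_*}\Big)^{1/2}.$$
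All three inequalities are equalities for $f_*$, which proves \eqref{eq.adm}. For the last claim, apply \eqref{eq.adm} to $f(x,v+x/\tau)$.
\end{proof}

We call a triple of numbers $(K,W,\beta)\in[0,\infty)^2\times[0,1]$ \emph{admissible} if it satisfies \eqref{eq.adm}, and we then write $P=(n-2\beta)W$. The next lemma says that the virial has a sign in the whole potential well. The factor $\eta(\beta)$ is needed here, because the Yukawa kernel is not homogeneous.

\begin{lemma}\label{lm.well}
Let $e_0<\E_*$. There is $\delta>0$ such that every admissible triple with $K\leq K_*$ and $K-W\leq e_0$ satisfies
$$K-W\geq\frac{\E_*}{K_*}K,\qquad P\leq(2-\delta)K.$$
\end{lemma}

\begin{proof}
By \eqref{eq.adm} we have $W\leq W_*K/K_*=K/\sigma$. This is the first inequality, and it implies $K<K_*$.

The triples in question form a compact set, on which $P\lesssim K^\sigma$. It is therefore enough to show that $P<2K$ when $K>0$. Suppose that $P\geq2K>0$. For $0<\lambda\leq1$ the triple $(\lambda K,\lambda^\sigma W,\beta)$ is admissible, and $\lambda K-\lambda^\sigma W$ is non-decreasing in $\lambda$ because $\sigma W\leq K$. Choosing $\lambda$ suitably, we may assume that $P=2K>0$. Then $0<\beta<1$, and
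$$W=\frac{2K}{n-2\beta},\qquad W_*=\frac{2K_*}{n-2\beta_*}.$$
Inserting this in \eqref{eq.adm}, we get
\begin{equation}\label{eq.Klow}
\Big(\frac K{K_*}\Big)^{\sigma-1}\geq\frac{n-2\beta_*}{(n-2\beta)\eta(\beta)}.
\end{equation}
Since $K<K_*$ and $\eta\leq1$, we must have $\beta<\beta_*$. Using \eqref{eq.Klow} once more,
$$K-W=K\,\frac{n-2-2\beta}{n-2\beta}\geq\E_*\frac{\Theta(\beta)}{\Theta(\beta_*)},\qquad\Theta(\beta):=\frac{n-2-2\beta}{n-2\beta}\big[(n-2\beta)\eta(\beta)\big]^{-\frac{n+2}{n-2}}.$$
For $n=3$, $\Theta$ is a positive multiple of $(1-2\beta)(3-2\beta)^{-6}(1-\beta)^{-7/2}\beta^{-3/2}$, and
$$(\log\Theta)'=\frac{(10\beta-3)(3-12\beta+8\beta^2)}{2\beta(1-\beta)(1-2\beta)(3-2\beta)}.$$
This is negative on $(0,\frac3{10})$, where $3-12\beta+8\beta^2>\frac3{25}$. For $n=4$, $\Theta$ is a positive multiple of $(2-\beta)^{-4}\beta^{-2}$, and $(\log\Theta)'=\frac{6\beta-4}{\beta(2-\beta)}$ is negative on $(0,\frac23)$. In both cases $\Theta(\beta)>\Theta(\beta_*)$. Hence $K-W>\E_*$, a contradiction.
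\end{proof}

\begin{lemma}\label{lm.trap}
If \eqref{eq.boot} holds at $t=t_1$, then $\tau^2\Kt$ is bounded on $[0,T^+)$.
\end{lemma}

\begin{proof}
Let $[t_1,T)$ be the largest interval on which \eqref{eq.boot} holds. On this interval, Lemmas \ref{lm.GN} and \ref{lm.well} and \eqref{eq.pc} give $H'\leq0$, so that
$$H\leq H(t_1)<\E_*,\qquad\Kt\leq\frac{K_*}{\E_*}H\leq\frac{K_*}{\E_*}H(t_1)<K_*.$$
This improves \eqref{eq.boot}, hence $T=T^+$. Now take $e_0=H(t_1)$ in Lemma \ref{lm.well}. We obtain $\tau H'\leq-\delta\Kt\leq-\delta H$, and so $\Kt\lesssim H\lesssim\tau^{-\delta}$. By \eqref{eq.pc}, \eqref{eq.P} and \eqref{eq.adm},
$$(\tau^2H)'\leq(n-2)\tau W\lesssim\tau\Kt^\sigma\lesssim\tau^{-1-\delta(\sigma-1)}\,\tau^2H.$$
Gronwall's lemma bounds $\tau^2H$, and thus $\tau^2\Kt$.
\end{proof}

\subsection{Estimates for the Support of the Profile}\label{sec.support}

This subsection and the next one prove the following statement, in which nothing is assumed to be small.

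\begin{proposition}\label{pr.main}
If $\tau^2\Kt$ is bounded on $[0,T^+)$, then $T^+=\infty$ and $f$ disperses.
\end{proposition}

We work with the solution $g$ of \eqref{eq.g} on $[-1/t_0,s_+)$, where $s_+=-1/(T^++t_0)\leq0$. The hypothesis says that $\iint|p|^2g\lesssim1$. We want to bound $|p|$ on the support of $g$.

Let $1=\sum_{j\geq0}\chi_j(p)$ be a smooth partition of unity with $\chi_j\geq0$ and $|\nabla\chi_j|\lesssim2^{-j}$. Here $\chi_0$ is supported in $\{|p|\leq2\}$, and $\chi_j$ in $\{2^{j-1}\leq|p|\leq2^{j+1}\}$ for $j\geq1$. With $\varrho_{-1}=0$, set
$$\varrho_j=\rho(\chi_jg),\qquad\tilde\varrho_j=\varrho_{j-1}+\varrho_j+\varrho_{j+1},\qquad F_j=\Gamma_s*\varrho_j.$$
Then $F=\sum_jF_j$, and
\begin{equation}\label{eq.trivial}
\|\varrho_j\|_{L^\infty}\lesssim2^{nj},\qquad\|\varrho_j\|_{L^1}\lesssim2^{-2j}.
\end{equation}
For $[a,b]\subset[-1/t_0,s_+)$, we define
$$D_j=\|\varrho_j(a)\|_{L^1}+2^{-j}\int_a^b\!\!\int\tilde\varrho_j|F|\dd q\dd s,\qquad X_j=\int_a^b\!\!\int\varrho_j^{1+3/n}\dd q\dd s.$$
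The number $D_j$ controls the total mass which passes through the $j$-th shell.

\begin{lemma}\label{lm.bilinear}
With constants independent of $a$ and $b$, we have
\begin{gather}
D_j\lesssim\|\varrho_j(a)\|_{L^1}+(b-a),\label{eq.D0}\\
\sup_{[a,b]}\|\varrho_j\|_{L^1}\lesssim D_j,\qquad X_j\lesssim2^jD_j^{1+1/n},\label{eq.X}\\
\int_a^b\|F_l\|_{L^\infty}\dd s\lesssim2^{3l}D_l^{1/4},\label{eq.Fl}\\
\int_a^b\!\!\int\varrho_i|F_l|\dd q\dd s\lesssim\min\Big\{X_i^{\frac n{n+3}}X_l^{\frac3{n+3}},\ 2^{3l}D_iD_l^{1/4}\Big\}.\label{eq.bilinear}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq.bath}, $\rho(g)$ is bounded in $L^{1+2/n}$. Hence $F$ is bounded in $L^{(n+2)/3}$, by \eqref{eq.force1} with $k=2$. The dual exponent is $\frac{n+2}{n-1}$, and \eqref{eq.trivial} gives
$$\|\tilde\varrho_j\|_{L^{\frac{n+2}{n-1}}}\lesssim(2^{-2j})^{\frac{n-1}{n+2}}(2^{nj})^{\frac3{n+2}}=2^j.$$
This proves \eqref{eq.D0}. Estimate \eqref{eq.X} is Lemma \ref{lm.average} for $u=\chi_jg$, $R=gF\cdot\nabla\chi_j$ and $L=2^{j+1}$, since $\chi_{j-1}+\chi_j+\chi_{j+1}=1$ on the support of $\chi_j$. Next, \eqref{eq.Fl} follows from \eqref{eq.force2} and \eqref{eq.X}, because $|s|^{-3/4}$ is integrable. The first bound in \eqref{eq.bilinear} follows from H\"older's inequality and \eqref{eq.force1} with $k=3$. The second follows from \eqref{eq.X} and \eqref{eq.Fl}.
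\end{proof}

So far the $D_j$ are only bounded. To make them decay we need a small parameter, and we use the length of the time interval.

\begin{lemma}\label{lm.start}
There is $a<s_+$ such that $D_j\lesssim2^{-j}$, uniformly in $b\in(a,s_+)$.
\end{lemma}

\begin{proof}
Let $\epsilon=s_+-a$, and let $j_0=j_0(a)$ be such that $\varrho_j(a)=0$ for $j\geq j_0$. Set
$$d=\sup_{j\geq j_0}2^jD_j.$$
This number is finite, since $g$ has compact support on $[a,b]$, and we may assume $d>0$. By \eqref{eq.D0}, we have $D_l\lesssim1$ for all $l$, and $D_l\lesssim\min\{\epsilon,d2^{-l}\}$ for $l\geq j_0$. Writing $y_l=2^l\epsilon/d$, we deduce from \eqref{eq.X} that
$$X_l\lesssim d\,\epsilon^{1/n}\min\{y_l,y_l^{-1/n}\},\qquad l\geq j_0.$$
The last factor decays geometrically on both sides of $y_l=1$. Hence
$$\sup_{i\geq j_0}X_i\lesssim d\,\epsilon^{1/n},\qquad\sum_{l\geq j_0}X_l^{\frac3{n+3}}\lesssim(d\,\epsilon^{1/n})^{\frac3{n+3}}.$$
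For $j>j_0$ we apply \eqref{eq.bilinear} with $|i-j|\leq1$, using the second bound for $l<j_0$ and the first for $l\geq j_0$. This gives
$$2^jD_j\leq C2^{3j_0}+C\epsilon^{1/n}d,$$
with $C$ independent of $a$ and $b$. The same inequality holds for $j=j_0$, since $D_{j_0}\lesssim1$. We fix $a$ so that $C\epsilon^{1/n}\leq\frac12$. Then $d\leq2C2^{3j_0}$ for all $b$.
\end{proof}

We keep this value of $a$ and let $b\to s_+$. By monotone convergence, Lemmas \ref{lm.bilinear} and \ref{lm.start} hold on $[a,s_+)$.

\begin{lemma}\label{lm.gain}
Let $1\leq\gamma\leq12$. If $D_j\lesssim2^{-\gamma j}$, then $D_j\lesssim2^{-(\gamma+1/200)j}$.
\end{lemma}

\begin{proof}
By \eqref{eq.X}, $X_j\lesssim2^{-\xi j}$ with $\xi=(1+\frac1n)\gamma-1>0$. Set $\theta=\frac{12+\gamma}{36}$. For $j\geq j_0$, we use the second bound in \eqref{eq.bilinear} when $l\leq\theta j$, and the first when $l>\theta j$. We get
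$$2^{\gamma j}D_j\lesssim2^{-j}\sum_{l\leq\theta j}2^{(3-\gamma/4)l}+2^{-\nu j},\qquad\nu:=1-\gamma+\xi\,\frac{n+3\theta}{n+3}.$$
Since $\theta(3-\gamma/4)=1-\gamma^2/144$, the first term is at most $(1+j)2^{-j/144}$. For the second we use $n\leq4$:
\begin{align*}
(n+3)\nu&=3(1-\theta)+\gamma\Big(3\theta\Big(1+\frac1n\Big)-2\Big)\\
&\geq3(1-\theta)+\gamma\Big(\frac{15}4\theta-2\Big)=\frac5{48}(\gamma-4)^2+\frac13.
\end{align*}
Thus $\nu\geq\frac1{21}$, and the lemma follows.
\end{proof}

Starting from Lemma \ref{lm.start} and applying Lemma \ref{lm.gain} finitely many times, we reach $D_j\lesssim2^{-\gamma j}$ for some $\gamma>12$. Then \eqref{eq.Fl} gives
$$\int_a^{s_+}\|F\|_{L^\infty}\dd s\lesssim\sum_{l\geq0}2^{(3-\gamma/4)l}<\infty.$$
Since ${\rm d}p/{\rm d}s=F$ along characteristics, there is $L<\infty$ such that
\begin{equation}\label{eq.support}
|x-\tau v|\leq L\quad\text{on the support of }f(t),\qquad0\leq t<T^+.
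\end{equation}

\subsection{Estimates for the Derivatives}\label{sec.der}

\begin{proof}[End of the proof of Proposition \ref{pr.main}]
Let $h(t,y,v)=f(t,y+\tau v,v)$ and $E=\nabla\phi$. In this proof, $\|\cdot\|$ is the supremum norm. The profile $h$ solves
$$\mathcal Th:=\partial_th+V\cdot\nabla_{y,v}h=0,\qquad V(t,y,v)=(-\tau E,E)(t,y+\tau v).$$
By \eqref{eq.support},
$$\rho(f)(t,x)=\tau^{-n}\int_{|y|\leq L}h\Big(t,y,\frac{x-y}\tau\Big)\dd y.$$
Since $\nabla G\in L^1$, it follows that
\begin{equation}\label{eq.rhok}
\|\nabla^kE\|\lesssim\|\nabla^k\rho(f)\|\lesssim\tau^{-n-k}\|\nabla_v^kh\|,\qquad0\leq k\leq N.
\end{equation}
The case $k=0$ shows that the velocities stay bounded. So $h$ is supported in a fixed compact set, and $\rho(f)$ in $\{|x|\lesssim\tau\}$.

{\bf First derivatives.} Let $B=e+\|\nabla_yh\|+\tau^{-1/2}\|\nabla_vh\|$. Differentiating the equation, we find
\begin{equation}\label{eq.comm}
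\|\mathcal T\nabla_yh\|\lesssim\tau\|\nabla E\|B,\qquad\|\mathcal T\nabla_vh\|\lesssim\tau^2\|\nabla E\|B.
\end{equation}
By \eqref{eq.rhok} and \eqref{eq.log} with $\epsilon=1/B$, we have $\|\nabla E\|\lesssim\tau^{-n}\log B$. Integrating \eqref{eq.comm} along characteristics gives
$$B(t)\lesssim1+\int_0^t(t'+t_0)^{\frac32-n}B(t')\log B(t')\dd t'.$$
As $n\geq3$, the weight is integrable, so $B$ is bounded. Now \eqref{eq.rhok} gives $\|\nabla E\|\lesssim\tau^{-n-1/2}$, and \eqref{eq.comm} gives $\|\mathcal T\nabla_vh\|\lesssim\tau^{3/2-n}$. Therefore $h$ is bounded in $C^1$. The continuation criterion then shows that $T^+=\infty$.

{\bf Higher derivatives.} By \eqref{eq.rhok}, $\|V\|_{C^i}\lesssim\tau^{1-n}\|h\|_{C^i}$ for $i\leq N$. Let $2\leq k\leq N$ and assume that $h$ is bounded in $C^{k-1}$. Then
$$\|\mathcal T\nabla_{y,v}^kh\|\lesssim\sum_{i=1}^k\|V\|_{C^i}\|h\|_{C^{k-i+1}}\lesssim\tau^{1-n}\big(1+\|h\|_{C^k}\big),$$
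and $h$ is bounded in $C^k$ by Gronwall's lemma. Thus $h$ is bounded in $C^N$. Together with \eqref{eq.rhok} and the bound on the support of $\rho(f)$, this proves \eqref{eq.sharp}.

{\bf Scattering.} Writing $E=G*\nabla\rho(f)$, we get $\|\nabla^iE\|\lesssim\tau^{-n-i-1}$ for $i\leq N-1$. Hence $\|\partial_th\|_{C^{N-1}}\lesssim\|V\|_{C^{N-1}}\lesssim\tau^{-n}$. Since $f(t,x+tv,v)=h(t,x-t_0v,v)$, this gives \eqref{eq.scatter}, and $f$ disperses.
\end{proof}

\subsection{Proof of Theorems \ref{thm.high} and \ref{thm.gap}}

We first record a consequence of Proposition \ref{pr.main}:
\begin{equation}\label{eq.cont}
T^+<\infty\quad\Longrightarrow\quad\sup_{t<T^+}K[f(t)]=\infty.
\end{equation}
Indeed, $|I'|\leq2\sqrt{IK}$. So if $K$ is bounded on a bounded interval, then $I$ and $\tau^2\Kt$ are bounded there too. For $n=3$, Sobolev's inequality, interpolation and \eqref{eq.bath} give
$$W\lesssim\|\rho(f)\|_{L^{6/5}}^2\leq\|\rho(f)\|_{L^1}^{7/6}\|\rho(f)\|_{L^{5/3}}^{5/6}\lesssim K^{1/2}.$$
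By conservation of energy $K$ is bounded, so every solution is global in this dimension.

\begin{proof}[Proof of Theorem \ref{thm.high}]
By \eqref{eq.adm}, $K=K_*$ would imply $\E\geq\E_*$. Hence $K[f(t)]-K_*$ never vanishes, and it keeps its sign.

Suppose that $K[f_0]<K_*$. We have $\Kt(0)\to K[f_0]$ as $t_0\to\infty$, so \eqref{eq.boot} holds at $t=0$ for $t_0$ large. By Lemma \ref{lm.trap} and Proposition \ref{pr.main}, $f$ disperses.

Suppose that $K[f_0]>K_*$. Then $W=K-\E>W_*$ at all times, and $\|\rho(f)\|_{L^2}^2\geq2W$ by Plancherel's theorem. It remains to prove blow-up for $n=4$. We divide all energies by $\E_*$, so that $\E_*=1$, $K_*=4$ and $W_*=3$. Let $w=(1-\beta)W$. By \eqref{eq.P} and \eqref{eq.virial},
$$I''=2(\E-w).$$
We claim that $w>1$. Since $\eta(\beta)^3=\frac{27}4(1-\beta)\beta^2$, the cube of \eqref{eq.adm} reads
$$\Big(\frac{32}{27}\Big)^2W^6\leq K^4\,w(W-w)^2.$$
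We know that $W>3$ and $K<W+1$. The function $w\mapsto w(W-w)^2$ increases on $[0,W/3]$, so $w\leq1$ would give
$$\frac{32}{27}<\Big(1+\frac1W\Big)^2\Big(1-\frac1W\Big).$$
This is impossible, because the maximum of $(1+y)^2(1-y)$ on $[0,1]$ is $\frac{32}{27}$. Hence $I''<2(\E-1)<0$. As $I\geq0$, we must have $T^+<\infty$, and $K$ is unbounded by \eqref{eq.cont}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.gap}]
Take $t_0=1$ and suppose that $f$ does not disperse. The inequality $\Kt<\E_*$ implies \eqref{eq.boot}. By Lemma \ref{lm.trap} and Proposition \ref{pr.main}, we therefore have $\Kt\geq\E_*$ at all times. From \eqref{eq.pc} and $P\leq nW$, we get
$$(\tau H)'=-\Kt+P-W\leq-\E_*+(n-1)W,\qquad\tau H\geq\tau(\E_*-W).$$
Let $Y(t)=\int_0^tW$. Integrating the first inequality and using the second, we obtain $\tau Y'+(n-1)Y\geq2\E_*\tau-C$, that is,
$$(\tau^{n-1}Y)'\geq2\E_*\tau^{n-1}-C\tau^{n-2}.$$
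Thus $Y\geq\frac2n\E_*\tau-C'$, which is the claim.
\end{proof}

\section{The 2-Dimensional V-Y System}

We now prove Theorem \ref{thm.low}. Let $n=2$ and $A=\|f_0\|_{L^\infty}$. If $R(t)$ is the radius of the velocity support, then \eqref{eq.green} gives
$$\|\nabla\phi\|_{L^\infty}\lesssim\|\rho(f)\|_{L^1}^{1/2}\|\rho(f)\|_{L^\infty}^{1/2}\lesssim R(t).$$
So $R$ is bounded on bounded intervals. By \eqref{eq.log} and Gronwall's lemma, the same is true of the $C^1$ norm. Hence the solution is global.

\subsection{Decay below the Threshold}

In the plane, \eqref{eq.P} gives $P-2W=-\|\nabla\phi\|_{L^2}^2\leq0$. The proof of \eqref{eq.pc} is also valid for $t_0=0$ and $t>0$, and we make this choice. Then $t^2H$ is non-increasing, so
\begin{equation}\label{eq.H2}
H(t)\leq I(0)\,t^{-2}.
\end{equation}
Since $\kappa_2=1/(4\pi)$, inequality \eqref{eq.bath} applied to $A^{-1}f(t,x,v+x/t)$ gives
\begin{equation}\label{eq.W2}
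W\leq\frac12\|\rho(f)\|_{L^2}^2\leq2\pi A\,\Kt.
\end{equation}
The same bound holds with $K$ in place of $\Kt$.

Let $2\pi A<1$. Then $H\geq(1-2\pi A)\Kt$, and therefore
$$\|\rho(f)(t)\|_{L^2}^2\leq\frac{2\pi A}{1-2\pi A}\,\frac1{t^2}\iint|x|^2f_0\dd x\dd v.$$
Interpolation with the conserved mass gives the upper bound in \eqref{eq.low}. Likewise $(1-2\pi A)K\leq\E$, so $I\lesssim t^2$ for $t\geq1$. Half of the mass thus lies in a disc of radius $Ct$, and H\"older's inequality gives the lower bound.

Let $2\pi A=1$. By \eqref{eq.H2}, \eqref{eq.W2} and \eqref{eq.yukawa},
$$\|\nabla\phi\|_{L^2}^2+\|\triangle\phi\|_{L^2}^2=\|\rho(f)\|_{L^2}^2-2W\leq2H\lesssim t^{-2}.$$
Nash's inequality gives $\|\phi\|_{L^2}^2\lesssim\|\phi\|_{L^1}\|\nabla\phi\|_{L^2}\lesssim t^{-1}$. Hence $\rho(f)=\phi-\triangle\phi$ tends to zero in $L^2$.

\subsection{Optimality of the Threshold}

Let $2\pi A>1$. Take $\chi\in C_c^\infty(\R^2)$ with $\chi\geq0$ and $\max\chi=1$, and set $f_0=A\chi(x/\lambda)\chi(v)$. Since $\int G=1$,
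$$\lim_{\lambda\to\infty}\lambda^{-2}\E[f_0]=\frac A2\int\chi\int|v|^2\chi-\frac{A^2}2\int\chi^2\,\Big(\int\chi\Big)^2.$$
As $\chi$ increases to the indicator function of the unit disc, the right-hand side tends to $\frac{\pi^2A}4(1-2\pi A)<0$. We can therefore choose $\chi$ and $\lambda$ so that $\E[f_0]<0$. For this solution,
$$\|\rho(f)(t)\|_{L^2}^2\geq2W\geq2|\E[f_0]|\qquad\text{for all }t\geq0.$$
This completes the proof of Theorem \ref{thm.low}.

\begin{thebibliography}{99}
\addcontentsline{toc}{section}{References}

\bibitem{BD} C. Bardos, P. Degond,
{\it Global existence for the Vlasov-Poisson equation in 3 space variables with small initial data,}
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 2 (1985), 101--118.

\bibitem{CHL} S.-H. Choi, S.-Y. Ha, H. Lee,
{\it Dispersion estimates for the two-dimensional Vlasov-Yukawa system with small data,}
J. Differential Equations 250 (2011), 515--550.

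\bibitem{Duan} X. Duan,
{\it Sharp decay estimates for the Vlasov-Poisson and Vlasov-Yukawa systems with small data,}
Kinet. Relat. Models 15 (2022), 119--146.

\bibitem{DHR} T. Duyckaerts, J. Holmer, S. Roudenko,
{\it Scattering for the non-radial 3D cubic nonlinear Schr\"odinger equation,}
Math. Res. Lett. 15 (2008), 1233--1250.

\bibitem{FOPW} P. Flynn, Z. Ouyang, B. Pausader, K. Widmayer,
{\it Scattering map for the Vlasov-Poisson system,}
Peking Math. J. 6 (2023), 365--392.

\bibitem{Hedberg} L. I. Hedberg,
{\it On certain convolution inequalities,}
Proc. Amer. Math. Soc. 36 (1972), 505--510.

\bibitem{Horst} E. Horst,
{\it On the classical solutions of the initial value problem for the unmodified non-linear Vlasov equation II,}
Math. Methods Appl. Sci. 4 (1982), 19--32.

\bibitem{HRV} H. Hwang, A. Rendall, J. Vel\'azquez,
{\it Optimal gradient estimates and asymptotic behaviour for the Vlasov-Poisson system with small initial data,}
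Arch. Ration. Mech. Anal. 200 (2011), 313--360.

\bibitem{IRW} M. Iacobelli, S. Rossi, K. Widmayer,
{\it On the stability of vacuum in the screened Vlasov-Poisson equation,}
arXiv:2410.17978, 2024.

\bibitem{IR} R. Illner, G. Rein,
{\it Time decay of the solutions of the Vlasov-Poisson system in the plasma physical case,}
Math. Methods Appl. Sci. 19 (1996), 1409--1413.

\bibitem{Katriadakis} E. Katriadakis,
{\it Global well-posedness for the four-dimensional repulsive Vlasov-Poisson system and for Vlasov-Riesz equations,}
arXiv:2609.09512, 2026.

\bibitem{KM} C. E. Kenig, F. Merle,
{\it Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case,}
Invent. Math. 166 (2006), 645--675.

\bibitem{Kwong} M. K. Kwong,
{\it Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$,}
Arch. Rational Mech. Anal. 105 (1989), 243--266.

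\bibitem{LMR} M. Lemou, F. M\'ehats, P. Rapha\"el,
{\it The orbital stability of the ground states and the singularity formation for the gravitational Vlasov Poisson system,}
Arch. Ration. Mech. Anal. 189 (2008), 425--468.

\bibitem{LP} P.-L. Lions, B. Perthame,
{\it Propagation of moments and regularity for the 3-dimensional Vlasov-Poisson system,}
Invent. Math. 105 (1991), 415--430.

\bibitem{PS} L. E. Payne, D. H. Sattinger,
{\it Saddle points and instability of nonlinear hyperbolic equations,}
Israel J. Math. 22 (1975), 273--303.

\bibitem{Perthame} B. Perthame,
{\it Time decay, propagation of low moments and dispersive effects for kinetic equations,}
Comm. Partial Differential Equations 21 (1996), 659--686.

\bibitem{Pfaffelmoser} K. Pfaffelmoser,
{\it Global classical solutions of the Vlasov-Poisson system in three dimensions for general initial data,}
J. Differential Equations 95 (1992), 281--303.

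\bibitem{Rein} G. Rein,
{\it Collisionless kinetic equations from astrophysics: the Vlasov-Poisson system,}
Handbook of Differential Equations: Evolutionary Equations, Vol. III, Elsevier, 2007, 383--476.

\bibitem{Serre1} D. Serre,
{\it Divergence-free positive symmetric tensors and fluid dynamics,}
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.

\bibitem{Serre2} D. Serre,
{\it Compensated integrability. Applications to the Vlasov-Poisson equation and other models of mathematical physics,}
J. Math. Pures Appl. 127 (2019), 67--88.

\bibitem{Serre3} D. Serre,
{\it Hard spheres dynamics: weak vs hard collisions,}
arXiv:2002.09157, 2020.

\bibitem{Smulevici} J. Smulevici,
{\it Small data solutions of the Vlasov-Poisson system and the vector field method,}
Ann. PDE 2 (2016), Art. 11.

\bibitem{Wang1} Z. Wang,
{\it A critical density estimate for the Vlasov-Poisson system: energy conservation and moment propagation,}
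arXiv:2607.26840, 2026.

\bibitem{Wang2} Z. Wang,
{\it Uniform velocity support for the repulsive Vlasov-Poisson system,}
arXiv:2611.30914, 2026.

\bibitem{Weinstein} M. I. Weinstein,
{\it Nonlinear Schr\"odinger equations and sharp interpolation estimates,}
Comm. Math. Phys. 87 (1983), 567--576.

\end{thebibliography}
\end{document}
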